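\documentclass[a4paper]{amsart}

\usepackage[a4paper,width=150mm,top=25mm,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\title{On the divisor function in arithmetic progressions to square-full moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}

\begin{document}

\begin{abstract}
In this paper we pass the exponent $\frac23$ of Selberg and Hooley for the divisor function in arithmetic progressions to every square-full modulus, and in particular to squares of primes. For the same moduli we go below the exponent $\frac34$ for small points on the modular hyperbola. The proof combines $p$-adic stationary phase with a version of Stepanov's method modulo $p^2$.
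\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many counting problems in number theory lead to a sum of Kloosterman sums. Estimating every term by Weil's bound gives a first result, and this result is often very hard to improve. A basic example is the distribution of the divisor function $\tau$ in residue classes. For $(a,q)=1$ put
\[
	E(X;q,a)=\sum_{\substack{n\leq X\\ n\equiv a \bmod q}}\tau(n)-\frac{1}{\varphi(q)}\sum_{\substack{n\leq X\\ (n,q)=1}}\tau(n).
\]
The argument of Selberg and Hooley gives
\begin{equation}
	E(X;q,a)\ll_\epsilon (q^{\frac12}+X^{\frac13})X^{\epsilon} \qquad (q\leq X), \label{eq:classical}
\end{equation}
see \cite{Ho57,PV15}. This is an asymptotic formula for $q\leq X^{\frac23-\epsilon}$. One expects such a formula up to $X^{1-\epsilon}$, and it is an old problem to pass $\frac23$ for individual $q$ and $a$. The same barrier appears in a geometric form. Weil's bound produces a solution of $yz\equiv a \bmod q$ with $1\leq y,z\ll q^{\frac34+\epsilon}$, and one would like to lower the exponent, see \cite{HB00,Sh12}. In both cases one needs cancellation in
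\begin{equation}
	\sum_{m\leq M}\sum_{n\leq N} S(m,an;q) \quad\text{ for } MN\approx q^{\frac12}. \label{eq:dual}
\end{equation}

Larger moduli can be reached on average over $q$, see \cite{Fo85,FI92}, or on average over $a$, see \cite{BHS05}. For individual progressions the barrier was passed by Irving \cite{Ir15} when $q$ is square-free and has only small prime factors. His exponent was improved in \cite{WX21}. Khan \cite{Kh16} treated $q=p^k$ for fixed $k\geq 7$, and Liu, Shparlinski and Zhang \cite{LSZ18} obtained a result which is uniform for large $k$. These four papers move the longer variable in \eqref{eq:dual} by multiples of a divisor of $q$. But both variables can be as short as $q^{\frac14}$, and for $q=p^2$, $p^3$ or $p^4$ no divisor is small enough. We know of no earlier result beyond $\frac23$ for these moduli.

Here we solve the problem for all square-full $q$. Let us describe the argument for $q=p^2$. Stationary phase turns the Kloosterman sum into $e(\pm 2\sqrt{amn}/p^2)$. The shift $n\mapsto n+uv$, used as in \cite{Bu62,FI85}, then leads to very short sums
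\[
	\sum_{v\leq V} e\left(\frac{s\sqrt{r+v}}{p^2}\right),
\]
indexed by about $MN^2\geq p^{\frac32}$ pairs $(r,s)$. The usual moment computation allows about $p^2$ of these sums to be large, which is too many. We show that, after discarding a sparse set of classes $r \bmod p$, only about $p$ of them are large. The reason is that sums of many square roots, taken together with their derivatives, cannot concentrate on any sparse set modulo $p^2$. This is Proposition~\ref{pr:jets}, which is the main new ingredient.

Its proof draws on several known ideas. Applying the polynomial method to curves lifted to a space of jets is due to Ellenberg, Solymosi and Zahl \cite{ESZ16}. We record the second $p$-adic digit of a function by a $p$-derivation in the sense of Buium \cite{Bu96}. This digit satisfies a differential equation, which we use as Mit'kin \cite{Mi92} and Heath-Brown \cite{HB96} used the equation of the truncated logarithm in Stepanov's method. Finally, we count solutions of a differential equation by their initial values, as in \cite{Ko15}.

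Our saving is effective but extremely small. For the moduli treated in \cite{Ir15,WX21,Kh16,LSZ18} the exponents found there are better. The method says nothing about prime moduli, because it starts from an exact evaluation of the Kloosterman sum.

\subsection{The main results}

We call $p$ a \emph{simple prime factor} of $q$ if $p\mid q$ and $p^2\nmid q$. A square-full number has no simple prime factors, so that it satisfies the hypothesis on $q$ in each of the following theorems. All implied constants in these theorems are absolute.

\begin{theorem}\label{th:divisor}
There is an absolute constant $\delta>0$ with the following property. Suppose that $q\leq X^{\frac23+\delta}$ has no simple prime factor larger than $q^{\delta}$. Then, for all $a$ co-prime to $q$,
\[
	E(X;q,a)\ll \frac{X^{1-\delta}}{q}.
\]
\end{theorem}

Besides the square-full moduli this covers all sufficiently smooth moduli, square-free or not. We deduce it from a count of points in boxes.

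\begin{theorem}\label{th:box}
There is an absolute constant $\delta>0$ with the following property. Suppose that $q$ has no simple prime factor larger than $q^{\delta}$ and that $(a,q)=1$. Let $I_1,I_2$ be intervals of lengths $L_1,L_2\leq q$ with $L_1L_2\geq q^{\frac32-\delta}$. Then
\[
	\sharp\{(y,z)\in \Z^2\cap (I_1\times I_2)\colon yz\equiv a \bmod q\}=\frac{\varphi(q)}{q^2}L_1L_2\left(1+O(q^{-\delta})\right).
\]
\end{theorem}

In particular, if $q$ is large and square-full, every reduced class is a product of two positive integers below $q^{\frac34-\frac{\delta}{2}}$. Both results rest on the following estimate for \eqref{eq:dual}. We write $\Kl(n;q)=q^{-\frac12}S(1,n;q)$.

\begin{theorem}\label{th:kl}
There is an absolute constant $\kappa>0$ with the following property. Suppose that $q$ has no simple prime factor larger than $q^{\kappa}$ and that $(a,q)=1$. If $1\leq M\leq N$ and $MN\leq q^{\frac12+\kappa}$, then
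\[
	\sum_{m\leq M}\sup_{\theta\in\R}\Big\vert\sum_{n\leq N}\Kl(amn;q)e(\theta n)\Big\vert\ll q^{\frac12-\kappa}.
\]
\end{theorem}

\subsection{Notation and prerequisites}

We write $e(x)=\exp(2\pi i x)$, and $\E$ denotes an average over a finite set. A range such as $n\leq N$ refers to positive integers. The letter $c$ stands for a positive absolute constant which may change from line to line. We always assume that $q$ is large, and we use the divisor bound without comment. Throughout the paper
\[
	V=\lceil q^{10^{-5}}\rceil.
\]
We put $\Z_\rho=\prod_{p\mid\rho}\Z_p$. If $\xi\in\Z_\rho$ and $d$ divides a power of $\rho$, then $\xi/d$ is a well defined element of $\Q/\Z$.

The Kloosterman sums $S(m,n;q)=\sum_{x\bar{x}\equiv 1 \bmod q}e((mx+n\bar x)/q)$ are real and satisfy $\abs{\Kl(n;q)}\leq\tau(q)$, see \cite[Corollary~11.12]{IK04}. For co-prime $q_0$ and $q_1$ we have
\begin{equation}
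	\Kl(n;q_0q_1)=\Kl(\bar q_1^2n;q_0)\Kl(\bar q_0^2n;q_1). \label{eq:mult}
\end{equation}
We also need the identity of Selberg and Kuznetsov,
\begin{equation}
	S(m,n;q)=\sum_{g\mid(m,n,q)}g\,S(1,mn/g^2;q/g), \label{eq:selberg}
\end{equation}
for which we refer to \cite{Ma90}. If $p\nmid\beta$ and $w_1,\dots,w_L$ are distinct modulo $p$, then \cite[Proposition~3.2]{FGKM14} gives
\begin{equation}
	\sum_{n \bmod p}\prod_{i=1}^L\Kl(\beta(n+w_i);p)\ll_L p^{\frac12}. \label{eq:products}
\end{equation}

Finally we recall Weyl's method, see \cite[Lemmas~2.3 and 2.4]{Va97}. For $j,H\geq1$ let $W_j(\alpha;H)$ be the supremum of $H^{-1}\abs{\sum_{v\in I}e(f(v))}$ over all intervals $I$ of length at most $H$ and all real polynomials $f(v)=\alpha v^j+\text{lower terms}$. Then
\begin{equation}
	W_j(\alpha;H)^{2^{j-1}}\ll_j \frac1H+\E_{h_1,\dots,h_{j-1}\leq H}\min\left(1,\frac{1}{H\Vert j!\,\alpha h_1\cdots h_{j-1}\Vert}\right). \label{eq:weyl1}
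\end{equation}
If $\alpha$ is rational with exact denominator $b$, then
\begin{equation}
	W_j(\alpha;H)^{2^{j-1}}\ll_j H^{o(1)}\left(b^{-1}+H^{-1}+bH^{-j}\right). \label{eq:weyl2}
\end{equation}

\section{Reducing to sums of Kloosterman sums}

In this section we assume Theorem~\ref{th:kl} and derive the other two theorems.

\begin{proof}[Proof of Theorem~\ref{th:box}]
We may assume $\kappa\leq10^{-5}$ and $L_1\geq L_2$, and we take $\delta=\kappa/20$. We bound the characteristic function of $I_i$ from above and from below by non-negative smooth functions which differ from it only within $L_iq^{-\delta}$ of the end points. For such weights $f_1,f_2$ Poisson summation gives
\[
	\sum_{yz\equiv a \bmod q}f_1(y)f_2(z)=\frac1{q^2}\sum_{m,n\in\Z}\hat f_1\Big(\frac mq\Big)\hat f_2\Big(\frac nq\Big)S(m,an;q).
\]
The term $m=n=0$ is the main term, with relative error $O(q^{-\delta})$. Up to a negligible error we can restrict the sum to $\abs{m}\leq M=q^{1+2\delta}/L_1$ and $\abs{n}\leq N=q^{1+2\delta}/L_2$. Note that $1\leq M\leq N$ and $MN\leq q^{\frac12+5\delta}$. Since $\abs{S(0,n;q)}\leq(n,q)$, the other terms with $mn=0$ contribute $\ll L_1L_2q^{-2}N\tau(q)$, which is admissible.

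In the remaining terms we write $\hat f_2$ as an integral and apply \eqref{eq:selberg}. Their contribution is
\[
	\ll\frac{L_1L_2}{q}\sum_{g\mid q}\sum_{\pm}\Big(\frac gq\Big)^{\frac12}\sum_{m\leq M/g}\sup_\theta\Big\vert\sum_{n\leq N/g}\Kl(\pm amn;q/g)e(\theta n)\Big\vert.
\]
If $g>q^{6\delta}$, the summand is trivially $\ll q^{-4\delta+o(1)}$. If $g\leq q^{6\delta}$, then every simple prime factor of $q/g$ is at most $q^{6\delta}\leq(q/g)^{\kappa}$, and $MN/g^2\leq(q/g)^{\frac12+\kappa}$. Thus Theorem~\ref{th:kl} bounds the summand by $O((q/g)^{-\kappa})=O(q^{-10\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:divisor}]
By \eqref{eq:classical} we may assume $q\geq X^{\frac12}$. Let $4\eta$ be the constant in Theorem~\ref{th:box} and put $\delta=\eta/3$, so that $X\geq q^{\frac32-\eta}$. Set $Y=Xq^{-1-\eta}\geq 1$. We count pairs of positive integers with $yz\leq X$ and $yz\equiv a \bmod q$. It is enough to show that their number is independent of $a$ up to an error $O(X^{o(1)}Y)$.

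For a fixed $y\leq Y$ co-prime to $q$, the variable $z$ runs through one residue class in an interval, and we count it with error $O(1)$. The pairs with $z\leq Y<y$ are treated in the same way. We cover the region $y,z>Y$ by the disjoint boxes
\[
	(y_0,y_0(1+q^{-\eta})]\times(z_0,z_0(1+q^{-\eta})],\qquad y_0,z_0\in\{Y(1+q^{-\eta})^i\colon i\geq0\}.
\]
The boxes with $Xq^{-\eta}\leq y_0z_0\leq X(1+q^{-\eta})^{-2}$ have sides at most $q$ and area at least $q^{\frac32-4\eta}$. Their total area is $O(X\log X)$, and we apply Theorem~\ref{th:box} to each of them. In all other boxes the product $yz\leq X$ is confined to two intervals of length $O(qY)$. These contribute $O(X^{o(1)}Y)$.
\end{proof}

\section{The shape of Kloosterman sums to prime power moduli}

In this section we evaluate the local Kloosterman sums and use the result to remove small primes from the modulus. The first lemma goes back to Sali\'e \cite{Sa32}.

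\begin{lemma}\label{lm:salie}
Let $k\geq2$, and $k\geq8$ if $p=2$. Then
\[
	\Kl(n;p^k)=\sum_{\substack{y\in\Z_p^\times\\ y^2=n}}\gamma(y)e\Big(\frac{2y}{p^k}\Big),\quad\text{ where }\gamma(y)=p^{-\frac k2}\sum_{w \bmod p^k}e\Big(\frac{yw^2}{p^k}\Big).
\]
\end{lemma}
\begin{proof}
Put $\mathbf{p}=p$ for odd $p$ and $\mathbf{p}=8$ for $p=2$. The phase $(x+n\bar x)/p^k$ is linear on classes modulo $p^{\lceil k/2\rceil}$. Hence only the classes with $x^2\equiv n \bmod p^{\lfloor k/2\rfloor}$ contribute. So the sum vanishes unless $n=y^2$ with $y\in\Z_p^\times$, and we may then restrict it to $x=\pm y(1+z)$ with $z\in\mathbf{p}\Z_p$. Here $x+n\bar x=\pm y(2+w^2)$, where $w=z/\sqrt{1+z}$, and $z\mapsto w$ is an isometry of $\mathbf{p}\Z_p$. By the same linearisation the terms with $\mathbf{p}\nmid w$ do not contribute to $\gamma(\pm y)$.
\end{proof}

The Gau\ss\ sum $\gamma(y)$ is bounded and depends only on $y \bmod \mathbf{p}$. If $q_1$ is odd and square-full, then its classical evaluation and \eqref{eq:mult} give
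\begin{equation}
	\Kl(n;q_1)=\varepsilon\sum_{\substack{y\in\Z_{q_1}^\times\\ y^2=n}}\Big(\frac{y}{q_1}\Big)e\Big(\frac{2y}{q_1}\Big), \label{eq:salie}
\end{equation}
where $\varepsilon$ has modulus one and depends only on $q_1$. Further, if $y^2=\beta z$ is a unit and $h\in2\mathbf{p}\Z_p$, then
\begin{equation}
	y\sum_{\nu\geq0}\binom{1/2}{\nu}\Big(\frac hz\Big)^{\nu} \label{eq:taylor}
\end{equation}
is the square root of $\beta(z+h)$ congruent to $y$ modulo $\mathbf{p}$. Recall that $4^\nu\binom{1/2}{\nu}\in\Z$.

Next we apply the $q$-analogue of van der Corput's method, see \cite{HB78,GR90}. It will be important later that all shifts may be multiplied by a common factor $u$. Put
\[
	K(m)=\sup_{\theta}\frac1N\Big\vert\sum_{n\leq N}\Kl(amn;q)e(\theta n)\Big\vert.
\]

\begin{lemma}\label{lm:vdc}
There is an absolute constant $l\geq 1$ with the following property. Let $q=q_0q_1$ with $(q_0,q_1)=1$, and let $B$ be the maximum of $V$ and the prime factors of $q_0$. Then there are divisors $b_1,\dots,b_l$ of $q_0$ such that, for all $m$ and all $u\leq U=N/(BV)$,
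\[
	K(m)^{2^l}\ll q^{o(1)}\Big(\frac1V+\E_{h_1,\dots,h_l\leq V}T(m,u,h)\Big).
\]
Here $a_1=a\bar q_0^2$, $w_\omega=\sum_i\omega_ib_ih_i$ for $\omega\in\{0,1\}^l$, and
\[
	T(m,u,h)=\max_{I}\frac1N\Big\vert\sum_{n\in I}\prod_{\omega}\Kl(a_1m(n+uw_\omega);q_1)\Big\vert,
\]
the maximum being taken over intervals $I\subset[1,N]$.
\end{lemma}
\begin{proof}
Let $\mathcal{P}(d,j)$ be the set of functions $g\colon\Z\to\C$ with $\abs{g}\leq1$ which, on each class modulo $d$, are a constant multiple of $e(f(n))$ for a real polynomial $f$ of degree at most $j$. This set is stable under products, conjugation, shifts and $n\mapsto mn$. Write $\Delta_wg(n)=g(n+w)\overline{g(n)}$. If $d\mid w$ and $j\geq 1$, then $\Delta_w$ maps $\mathcal{P}(d,j)$ to $\mathcal{P}(d,j-1)$.

Put $j=2\cdot10^5$. For $p^k\,\Vert\, q_0$ let $i\leq k$ be maximal with $p^i\leq B$. Then either $i=k$, or $p^i>B^{\frac12}$ and therefore $k\leq ij$. Let $d_p=p^i$ for odd $p$ and $d_2=2^{\min(k,i+7)}$. If $d_p=p^k$, then $\Kl(\cdot\,;p^k)$ is periodic modulo $d_p$. Otherwise Lemma~\ref{lm:salie} and \eqref{eq:taylor} show that it is a bounded multiple of a sum of two elements of $\mathcal{P}(d_p,j)$. We group the $d_p$ into products of size $O(B)$, all but one of which exceed $B^{\frac12}$. After adding empty products we have exactly $j+1$ of them, say $D_0,\dots,D_j$. By \eqref{eq:mult} the function $\Kl(amn;q)e(\theta n)$ is then a linear combination, with coefficients of total size $q^{o(1)}$, of functions
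\[
	g_0(n)\cdots g_j(n)\Kl(a_1mn;q_1),\qquad g_\nu\in\mathcal{P}(D_\nu,j).
\]

Now suppose that $\abs{f},\abs{g}\leq1$, that $f$ is supported on $[1,N]$, and that $g$ has period $b\ll N/V$. We have $\sum_ng(n)f(n)=\sum_ng(n)\E_{h\leq V}f(n+bh)$, and the Cauchy--Schwarz inequality yields
\[
	\Big\vert\frac1N\sum_ng(n)f(n)\Big\vert^2\ll\frac1V+\E_{h\leq V}\Big\vert\frac1N\sum_n\Delta_{bh}f(n)\Big\vert.
\]
We apply this $j$ times with $g=1$ and $b=uD_0$. The factor coming from $g_0$ has now become periodic, and one more application removes it. The factors coming from the other $g_\nu$ stay in their sets, and we remove them in the same way. This proves the lemma with $l=(j+1)^2$.
\end{proof}

We close this section with a standard fact on polynomial congruences.

\begin{lemma}\label{lm:gcd}
Let $R\in\Z[t_1,\dots,t_r]$ be non-zero and let $1\leq G\leq d\leq q$. Let each $t_i$ run through an arithmetic progression with at least $V$ terms and with difference co-prime to $d$. Then the proportion of $t$ with $(R(t),d)\geq G$ is $\ll_R q^{o(1)}(V^{-1}+G^{-c_R})$ for some $c_R>0$.
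\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. View $R$ as a polynomial in $t_r$ of degree at most $D$, where $D\geq1$, and choose a non-zero coefficient $R_1$. By induction we may discard the $t$ with $(R_1(t),d)\geq G^{\frac12}$. For the other values of $t_1,\dots,t_{r-1}$, the variable $t_r$ must be a root of a primitive polynomial modulo some $g\mid d$ with $g\geq G^{\frac12}$. Factoring this polynomial over $\overline{\Q}_p$ shows that its roots modulo $p^k$ lie in at most $D$ classes modulo $p^{\lceil k/D\rceil}$. Thus $t_r$ lies in $q^{o(1)}$ classes modulo a divisor of $g$ which is at least $g^{1/D}$. Summing over $g$ completes the proof.
\end{proof}

\section{The distribution of sums of square roots modulo $p^2$}

This section contains the tool for the large primes. Let $p$ be an odd prime and fix $\beta\in\Z_p^\times$. Let $S$ be a set of $t$ integers which are distinct modulo $p$. By a \emph{point} of $S$ we mean a tuple $(x,(y_v)_{v\in S})$ with
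\[
	x\in\Z_p,\quad x^p=x,\quad y_v\in\Z_p^\times,\quad y_v^2=\beta(x+v).
\]
There are at most $2^tp$ points. The derivatives of $\sum_v y_v$ with respect to $x$ are
\begin{equation}
	F_j=j!\binom{1/2}{j}\sum_{v\in S}y_v(x+v)^{-j}. \label{eq:Fj}
\end{equation}
We write $\mathbf{F}=(F_0,F_1,F_2,F_3)$ and define the \emph{jet} of a point to be
\[
	(x \bmod p,\ \mathbf{F} \bmod p^2)\in J_p=\F_p\times(\Z/p^2\Z)^4.
\]

\begin{prop}\label{pr:jets}
Let $p$ be large in terms of $t$ and let $\Sigma\subset J_p$ have density at most $\sigma$. Then there is a family $\mathcal{B}$ of at most $p^{83}$ subsets of $\F_p$ with the following property. If $S \bmod p$ is not in $\mathcal{B}$, then only $O_t(\sigma^{\frac1{10}}p)$ points of $S$ have their jet in $\Sigma$.
\end{prop}

What matters is that the exponents $83$ and $\frac1{10}$ do not depend on $t$. In the next three subsections implied constants may depend on $t$.

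\subsection{The second digit}

Consider the ring
\[
	R_S=(\Z/p^2\Z)[x,y_v^{\pm1}\colon v\in S]\big/\big(y_v^2-\beta(x+v)\colon v\in S\big).
\]
It is flat over $\Z/p^2\Z$ and carries the derivation given by $x'=1$ and $y_v'=\beta/(2y_v)$. We have $F_j\in R_S$ and $F_j'=F_{j+1}$. The quotient $R_S/p$ is the coordinate ring of a smooth affine curve $C_S$ over $\F_p$. This curve is geometrically irreducible, because the $x+v$ are independent modulo squares. At every point above $x_0$ the function $x-x_0$ is a local parameter. By Hensel's lemma the points of $S$ correspond bijectively to $C_S(\F_p)$.

We say that a function on $C_S$ has \emph{height} at most $H$ if it is a polynomial of degree at most $H$ in $x$ and the $y_v^{\pm1}$. Such a function has $O(H)$ poles on the complete curve. If it is non-zero, it therefore has $O(H)$ zeros, counted with multiplicity.

\begin{lemma}\label{lm:digit}
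For $0\leq j\leq3$ there is a function $F_j^*$ on $C_S$ of height $O(p)$ such that $F_j\equiv F_j^p+pF_j^* \bmod p^2$ at every point of $S$, and such that on $C_S$ we have
\begin{equation}
	(F_j^*)'=x^{p-1}F_{j+1}^p-F_j^{p-1}F_{j+1}. \label{eq:ode}
\end{equation}
\end{lemma}
\begin{proof}
The polynomial $f_v=p^{-1}(\beta(x^p+v)-\beta^p(x+v)^p)$ lies in $\Z_p[x]$. The formulas
\[
	\Phi(x)=x^p,\qquad\Phi(y_v)=y_v^p+\frac{pf_v}{2y_v^p}
\]
respect the defining relations. They therefore define an endomorphism $\Phi$ of $R_S$ which lifts the Frobenius. By flatness there is for each $G\in R_S$ a unique $G^*\in R_S/p$ with $\Phi(G)=G^p+pG^*$. If $G=g(z)$, where $g$ is a polynomial with integer coefficients and $z=(y_v^{\pm1})_v$, then
\[
	G^*=\frac{g(z^p)-g(z)^p}{p}+\sum_i\frac{\partial g}{\partial z_i}(z^p)\,z_i^*,
\]
where the division is carried out in the polynomial ring. Since $x+v=y_v^2/\beta$ and $(y_v^{-1})^*=-y_v^{-2p}y_v^*$, we see that $F_j^*$ has height $O(p)$.

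A point of $S$ defines a homomorphism $\pi\colon R_S\to\Z/p^2\Z$. The maps $\pi\circ\Phi$ and $\pi$ agree on $x$ and agree modulo $p$. By Hensel's lemma they are equal, which gives the congruence. Finally we have the chain rule $\Phi(G)'=px^{p-1}\Phi(G')$. Indeed, both sides are derivations along $\Phi$ which agree on $x$, and hence on the $y_v$. Inserting $\Phi(G)=G^p+pG^*$ and dividing by $p$ yields \eqref{eq:ode}.
\end{proof}

\subsection{The auxiliary polynomial}

For a polynomial $P$ over $\F_p$ in variables $X$, $Y_j$ ($j\geq0$) and $Z_j$ ($0\leq j\leq 3$) we denote by $P\vert_S$ the function on $C_S$ obtained by substituting
\[
	X=x,\qquad Y_j=F_j,\qquad Z_j=F_j^*.
\]
We refer to the values of $x,F_0,\dots,F_4,F_0^*,\dots,F_3^*$ as the \emph{ten coordinates} of a point of $C_S$. For $1\leq D\leq p$ let $\mathcal{V}_D$ be the space of polynomials in $X,Y_0,\dots,Y_3,Y_4^p,Z_0,\dots,Z_3$ which have degree less than $Dp$ in each of $X,Y_0,\dots,Y_3$ and degree less than $D$ in each of $Y_4^p,Z_0,\dots,Z_3$. Its dimension is $D^{10}p^5$.

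\begin{lemma}\label{lm:aux}
Let $\Omega\subset\F_p^{10}$ have fewer than $D^{10}$ elements. Then there is a non-zero $P\in\mathcal{V}_D$ such that, for every $S$, the function $P\vert_S$ vanishes to order at least $p$ at each point of $C_S(\F_p)$ whose ten coordinates lie in $\Omega$.
\end{lemma}
\begin{proof}
For $b\in\F_p$ the polynomial $T^{p-1}-(T-b)^{p-1}$ has degree at most $p-2$. Let $\Lambda_b(T)$ be a primitive with $\Lambda_b(b)=0$. To $\xi=(x_0,b_0,\dots,b_4,c_0,\dots,c_3)\in\Omega$ we attach the algebra
\[
	A_\xi=\F_p[X,Y_0,\dots,Y_3]\big/\big((X-x_0)^p,(Y_0-b_0)^p,\dots,(Y_3-b_3)^p\big)
\]
of dimension $p^5$. We map $\mathcal{V}_D$ linearly to $A_\xi$ by the substitution
\[
	Y_4^p\mapsto b_4,\qquad Z_j\mapsto c_j+b_{j+1}\Lambda_{x_0}(X)-\Lambda_{b_j}(Y_j).
\]
Comparing dimensions we find a non-zero $P$ whose image in every $A_\xi$ is zero.

Take a point of $C_S(\F_p)$ with coordinates $\xi$ and maximal ideal $\mathfrak{m}$. We have $F_j^p\equiv b_j \bmod \mathfrak{m}^p$ for $0\leq j\leq4$. By \eqref{eq:ode} the derivative of
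\[
	F_j^*-c_j-b_{j+1}\Lambda_{x_0}(x)+\Lambda_{b_j}(F_j)
\]
lies in $\mathfrak{m}^{p-1}$. Since the function itself vanishes at the point, it lies in $\mathfrak{m}^p$. Thus $P\mapsto P\vert_S \bmod \mathfrak{m}^p$ factors through $A_\xi$, and the lemma follows.
\end{proof}

\subsection{Non-vanishing}

It remains to see that $P\vert_S$ is rarely zero.

\begin{lemma}\label{lm:nonzero}
Let $p$ be large in terms of $t$ and let $P\in\mathcal{V}_p$ be non-zero. Then the sets $S$ with $P\vert_S=0$ have at most $p^{83}$ different reductions modulo $p$.
\end{lemma}
\begin{proof}
Let $\partial$ be the derivation with
\[
	\partial X=1,\qquad\partial Y_j=Y_{j+1},\qquad\partial Z_j=X^{p-1}Y_{j+1}^p-Y_j^{p-1}Y_{j+1}.
\]
By \eqref{eq:ode} we have $(\partial Q)\vert_S=(Q\vert_S)'$. We define
\begin{align*}
	\mathcal{A}_i&=\F_p[X,Y_0,\dots,Y_i,Z_0,\dots,Z_i,Y_{i+1}^p,\dots,Y_4^p] &&(-1\leq i\leq4),\\
	E_i&=\frac{\partial}{\partial Y_i}-Y_i^{p-1}\frac{\partial}{\partial Z_i} &&(0\leq i\leq 4),
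\end{align*}
where for $i=4$ the variable $Z_4$ is omitted. For $Q\in\mathcal{A}_i$, $i\ge 0$, and $m\geq1$ induction on $m$ gives
\begin{equation}
	\partial^mQ\in(E_iQ)\,Y_{i+m}+\mathcal{A}_i[Y_{i+1},\dots,Y_{i+m-1}]. \label{eq:recursion}
\end{equation}

\textbf{Step I: Regular equations.} Let $Q\in\mathcal{A}_i$ have total degree $O(p^3)$ and degree less than $p$ in each $Z_j$. We claim that the conditions $Q\vert_S=0$ and $(E_iQ)\vert_S\neq0$ leave at most $p^{80}$ possibilities for $S \bmod p$.

The function $(E_iQ)\vert_S$ has height $O(p^3)$. Above all but $t$ values $x_0\in\F_{p^4}$ there is a point of $C_S(\F_{p^8})$. So we can choose such a point at which $(E_iQ)\vert_S$ does not vanish. There are at most $p^{80}$ possibilities for its ten coordinates. Since $(\partial^mQ)\vert_S=0$ for all $m$, we infer from \eqref{eq:recursion} that they determine the values of all $F_j$ at this point. By \eqref{eq:Fj} they determine $x_0$ and the sums $\sum_vy_v(x_0+v)^{-j}$ for $0\leq j<2t$. The $y_v$ are non-zero, so that two different sets $S \bmod p$ with the same data would give a singular Vandermonde matrix with at most $2t$ distinct nodes. This proves the claim.

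\textbf{Step II: Descent.} Let $Q\in\mathcal{A}_i$ have total degree $O(p^2)$ and degree less than $p$ in each $Z_j$. We write
\[
	Q=\sum_{0\leq \mu,\nu<p}Q_{\mu\nu}Y_i^\mu Z_i^\nu\quad\text{ with }Q_{\mu\nu}\in\mathcal{A}_{i-1},
\]
where only $\nu=0$ occurs if $i=4$. We claim that, apart from at most $p^{82}$ sets $S \bmod p$, the equation $Q\vert_S=0$ implies $Q_{\mu\nu}\vert_S=0$ for all $\mu$ and $\nu$.

Applying Step~I to $Q,E_iQ,E_i^2Q,\dots$ we may assume that $(E_i^kQ)\vert_S=0$ for all $k<p^2$. The operator $E_i^p$ is a derivation, and Wilson's theorem gives $E_i^pZ_i=-(p-1)!=1$ for $i\leq3$. It kills the other variables, so that
\begin{equation}
	E_i^p=\frac{\partial}{\partial Z_i}. \label{eq:wilson}
\end{equation}
Suppose that $Q_{\mu\nu}\vert_S\neq0$ for some $\mu$ and $\nu$. Choose first $\nu$ and then $\mu$ as large as possible. Since $E_i$ kills $\mathcal{A}_{i-1}$, we obtain $(E_i^{\mu+p\nu}Q)\vert_S=\mu!\,\nu!\,Q_{\mu\nu}\vert_S\neq0$. This is a contradiction.

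\textbf{Step III: Conclusion.} We start with $P\in\mathcal{A}_3$ and apply Step~II four times. Each time we pass to a non-zero coefficient, chosen independently of $S$. We arrive at a non-zero element of $\mathcal{A}_{-1}$ which vanishes on $C_S$. It has the form $\sum_{0\leq k<p}X^kQ_k^p$, where the $Q_k\in\F_p[X,Y_0,\dots,Y_4]$ have degree less than $p$ in each variable. Repeated differentiation shows that $Q_k\vert_S=0$ for all $k$. We fix a non-zero $Q_k\in\mathcal{A}_4$ and apply Step~II five more times. This leads to a non-zero polynomial in $X$ alone, which cannot vanish on $C_S$. Hence $S \bmod p$ is one of the at most $9p^{82}$ sets which were excluded along the way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:jets}]
We may assume that $\Sigma$ is non-empty and that $\sigma<1$. Then $D=\lfloor\sigma^{\frac1{10}}p\rfloor+1$ satisfies $D\leq\min(p,2\sigma^{\frac1{10}}p)$. The map $\xi\mapsto(\xi,(\xi-\xi^p)/p)$ is a bijection from $\Z/p^2\Z$ to $\F_p^2$. By Lemma~\ref{lm:digit} the jet of a point therefore lies in $\Sigma$ if and only if its ten coordinates lie in a set $\Omega$, independent of $S$, with $\sharp\Omega=p\,\sharp\Sigma<D^{10}$. We take $P$ from Lemma~\ref{lm:aux} and $\mathcal{B}$ from Lemma~\ref{lm:nonzero}. If $S \bmod p$ is not in $\mathcal{B}$, then $P\vert_S$ is a non-zero function of height $O(Dp)$. It has only $O(D)$ zeros of order at least $p$.
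\end{proof}

\begin{rem}
The proposition becomes false if $\Z/p^2\Z$ is replaced by $\F_p[\varpi]/(\varpi^2)$, because for $\beta=1$ and $S\subset\F_p$ all jets then lie in $\F_p^5$. The two rings are told apart by \eqref{eq:wilson}.
\end{rem}

\subsection{Large values of very short sums}

Let $\rho\leq q$ be a prime or a product of two distinct primes, each larger than $V$. We fix $\beta\in\Z_\rho^\times$ and a set $\mathcal{W}$ of $2^l$ integers which are distinct modulo each $p\mid\rho$. Points and jets over $\Z_\rho$ are defined one prime at a time. We identify a class modulo $\rho$ with its lift $x\in\Z_\rho$ whose component at $p$ satisfies $x^p=x$. For weights $\abs{\alpha(v,y)}\leq1$ and $\lambda\in(\Z[\frac1\rho]/\Z)^4$ we put
\[
	G_{x,\alpha}(\lambda)=\frac1V\sum_{v\leq V}\sum_{y}\alpha(v,y)\,e(\lambda\cdot\mathbf{F}),
\]
where $(x,y)$ runs through the points of $v+\mathcal{W}$ above $x$, and $\mathbf{F}$ is evaluated at $(x,y)$. Let $\ell=10^7$.

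\begin{lemma}\label{lm:large}
There is a set $\mathcal{E}$ of $O(\rho V^{-7})$ classes modulo $\rho$ with the following property. For all $x\notin\mathcal{E}$ and all weights $\alpha$, each coset of $(\rho^{-2}\Z/\Z)^4$ contains only $O(V^{161})$ elements $\lambda$ with $\abs{G_{x,\alpha}(\lambda)}\geq V^{-\frac1{2\ell}}$.
\end{lemma}
\begin{proof}
Call $\mathbf{v}\in\{1,\dots,V\}^\ell$ admissible if the $t=2^l\ell$ numbers $v_i+w$, $w\in\mathcal{W}$, are distinct modulo each $p\mid\rho$. In this case they form a set $S_{\mathbf{v}}$. The proportion of $\mathbf{v}$ which are not admissible is $O(V^{-1})$. Moreover $S_{\mathbf{v}} \bmod p$ determines $\mathbf{v}$ up to $O(1)$ choices.

Let $\Sigma\subset\prod_{p\mid\rho}J_p$ have density at most $\sigma$. We claim that, for all but $O(\rho^{83})$ admissible $\mathbf{v}$, only $O(\sigma^{\frac1{20}}\rho)$ points of $S_{\mathbf{v}}$ have their jet in $\Sigma$. If $\rho$ is prime, this follows from Proposition~\ref{pr:jets}. If $\rho=p_1p_2$, let $\Sigma_1\subset J_{p_1}$ be the set of elements over which the fibre of $\Sigma$ has density larger than $\sigma^{\frac12}$. Then $\Sigma_1$ has density at most $\sigma^{\frac12}$. The claim follows on applying the proposition to $\Sigma_1$ and to each of the at most $p_1^9$ fibres over its complement.

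For $\xi\in(\Z/\rho^2\Z)^4$ let $V^\ell\mu_x(\xi)$ be the number of pairs consisting of an admissible $\mathbf{v}$ and a point of $S_{\mathbf{v}}$ with jet $(x,\xi)$. The measure $\mu_x$ has total mass at most $4^t$. We put $\sigma=V^{-160}$ and
\[
	\Sigma_x=\{\xi\colon\mu_x(\xi)>4^t\sigma^{-1}\rho^{-8}\}.
\]
The set of $(x,\xi)$ with $\xi\in\Sigma_x$ has density at most $\sigma$. Since $\rho\leq V^{10^5}$, the claim implies
\[
	\sum_{x \bmod \rho}\mu_x(\Sigma_x)\ll\rho\,(V^{-8}+\rho^{83}V^{-\ell})\ll\rho V^{-8}.
\]
Let $\mathcal{E}$ be the set of $x$ with $\mu_x(\Sigma_x)>V^{-1}$. It has the required size.

Now take $x\notin\mathcal{E}$. After changing $\alpha$ we only need to treat the trivial coset. The vector $\mathbf{F}$ is additive under disjoint unions of the sets $S$. Expanding the $\ell$-th power therefore gives
\[
	G_{x,\alpha}(\lambda)^\ell=\sum_{\xi\notin\Sigma_x}f(\xi)e(\lambda\cdot\xi)+O(V^{-1}),
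\]
where $f$ does not depend on $\lambda$ and $\abs{f}\leq\mu_x$. By Parseval's identity the squared modulus of the sum on the right, summed over $\lambda$, is at most $\rho^8\sum_{\xi\notin\Sigma_x}\mu_x(\xi)^2\ll V^{160}$. Each $\lambda$ in question contributes $\gg V^{-1}$, and the proof is complete.
\end{proof}

\section{The size of short sums of Kloosterman sums}

In this section we prove Theorem~\ref{th:kl}. We will take $\kappa\leq\frac12\cdot10^{-5}$. If $MN<q^{\frac12}V^{-1}$, then Weil's bound suffices. Thus we can assume that
\begin{equation}
	q^{\frac12}V^{-1}\leq MN\leq q^{\frac12}V,\qquad N^2\geq q^{\frac12}V^{-1}, \label{eq:sizes}
\end{equation}
and that every prime factor $p>V$ of $q$ satisfies $p^2\mid q$. It is enough to show that $\E_{m\leq M}K(m)\ll q^{-c}$, for the theorem then holds as soon as $\kappa\leq c/2$. By Lemma~\ref{lm:vdc} and H\"older's inequality this follows if, for a suitable factorisation $q=q_0q_1$, the quantity $T(m,u,h)$ is $O(q^{-c})$ on average over $m$, over $h$ and over some non-empty set of $u\leq U$.

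The $b_i$ are co-prime to $q_1$. Hence, if $p\mid q_1$ and $p>V$, the $w_\omega$ are distinct modulo $p$ for all $h$ outside a set of density $O(V^{-1})$. We discard these $h$. We put
\[
	Y=Nq^{-\frac1{200}}\geq q^{0.24}
\]
and distinguish cases according to the largest prime factor $P^+$ of $q$. The first two cases follow the lines of \cite{Ir15,Kh16}, and in them we take $u=1$.

\medskip
\textbf{Case I: $P^+\leq V$.} If no prime power dividing $q$ exceeds $q^{\frac1{100}}$, then we can collect prime powers of the same kind. So we can always choose $q_1$, co-prime to $q_0=q/q_1$, of one of the following types.
\begin{enumerate}
\item[(a)] $q_1$ is square-free and $q^{\frac1{100}}\leq q_1\leq q^{\frac1{50}}$.
\item[(b)] $q_1$ is odd and square-full, and $q^{\frac1{100}}\leq q_1\leq q^{\frac1{50}}$.
\item[(c)] $q_1=p^k>q^{\frac1{100}}$.
\end{enumerate}

\textbf{Case I.1: Type (a).} Let $g$ be the greatest common divisor of $q_1$ and $\prod_{\omega\neq\omega'}(w_\omega-w_{\omega'})$. We split the sum over $n$ into complete periods and apply \eqref{eq:products} at the primes $p\nmid g$. If $p\mid m$, the same bound holds because $\Kl(0;p)=-p^{-\frac12}$. This gives
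\[
	T(m,1,h)\ll q^{o(1)}\Big(\frac{q_1}N+\Big(\frac g{q_1}\Big)^{\frac12}\Big).
\]
By Lemma~\ref{lm:gcd} we have $g<q_1^{1/2}$ for all $h$ outside a set of density $O(q^{-c})$, which settles this case.

\textbf{Case I.2: Types (b) and (c).} For type (b) put $j=1$ and $d=\prod_{p^k\Vert q_1}p^{\lceil k/2\rceil}$. For type (c) put $j=9$ and $d=p^{\lceil k/10\rceil}$. In both situations $d^j\mid q_1\mid d^{j+1}$, and $q_2=q_1/d^j$ satisfies
\[
	q^{\frac1{2000}}\leq q_2\leq d\leq Vq^{\frac1{10}}.
\]
We write $n=n_0+4dv$ with $n_0\leq4d$ and put $z_\omega=n_0+w_\omega$. The product of Kloosterman sums vanishes unless $m$ and all $z_\omega$ are co-prime to $q_1$. In that case Lemma~\ref{lm:salie} and \eqref{eq:taylor} express it as a combination of $q^{o(1)}$ polynomial phases in $v$ of degree at most $j$. The coefficients of $v^j$ are
\begin{equation}
	\frac{2\cdot4^j}{q_2}\binom{1/2}{j}\sum_\omega y_\omega z_\omega^{-j},\qquad y_\omega^2=a_1mz_\omega. \label{eq:leading}
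\end{equation}
Take the product of the last sum over all choices of the signs of the $y_\omega$. Up to a unit of $\Z_{q_1}$ the result is $R(n_0,b_1h_1,\dots,b_lh_l)$, where $R$ is an integral polynomial which depends only on $j$ and $l$. It is non-zero, because the square roots of the linear forms $t_0+\sum_i\omega_it_i$ are linearly independent over $\Q(t_0,\dots,t_l)$. By Lemma~\ref{lm:gcd} we have $(R,q_2)<q_2^{1/2}$ for all $(n_0,h)$ outside a set of density $O(q^{-c})$. For these $(n_0,h)$ the exact denominator $b$ of \eqref{eq:leading} satisfies $q_2^{1/2}\ll b\leq q_2$. The variable $v$ runs through an interval of length at most $H=N/(4d)$, and $H\geq q^{0.14}$. Thus \eqref{eq:weyl2} saves a power of $q$.

\medskip
\textbf{Case II: $V<P^+\leq Y$.} We take $p=P^+$ and $q_1=p^k\,\Vert\, q$, so that $2\leq k\leq10^5$. We may assume $p\nmid m$. Let $\beta=a_1m$ and $S=\{w_\omega\}$, and write $n=n_0+pv$. By \eqref{eq:salie} and \eqref{eq:taylor} we obtain one polynomial phase in $v$ for each point of $C_S(\F_p)$. Its degree is at most $k-1$, and the coefficient of $v^{k-1}$ is $\xi/p$ with $\xi=2F_{k-1}/(k-1)!$. The function $F_{k-1}$ has bounded height, and it is not constant because it has poles. It therefore takes each value $O(1)$ times, and
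\[
	T(m,1,h)\ll\E_{\xi \bmod p}W_{k-1}\Big(\frac\xi p;\frac Np\Big).
\]
We use H\"older's inequality and \eqref{eq:weyl1}. There the tuples whose product is divisible by $p$ have density $O(p^{-1})$. For every other tuple we average over $\xi$ first. We find that
\[
	T(m,1,h)^{2^{k-2}}\ll\frac1p+\frac{p\log p}{N}\ll\frac1V.
\]

\medskip
\textbf{Case III: $P^+>Y$.} Let $q_1$ be the part of $q$ composed of primes larger than $Y$, and let $\rho$ be its radical. Since $q_1$ is square-full and $Y^5>q$, it has one of the forms
\[
	p^2,\qquad p_1^2p_2^2,\qquad p^3,\qquad p^4.
\]
We have $B\leq Y$, so that $U$ is at least a fixed power of $q$. A prime factor of $q_0$ larger than $V$ is not simple, whence $B\leq Vq_0^{1/2}$. Together with \eqref{eq:sizes} this gives
\begin{equation}
	NU\geq q_1^{\frac12}V^{-3}\quad\text{ and }\quad MNU\geq q^{\frac14}q_1^{\frac12}V^{-4}. \label{eq:NU}
\end{equation}

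We fix $h$, put $\mathcal{W}=\{w_\omega\}$ and average over the $u\leq U$ co-prime to $q_1$. We may also assume $(m,q_1)=1$, since otherwise $T$ vanishes. Replacing $n$ by $n+uv$ with $v\leq V$ changes the sum over $I$ by $O(UV)=O(N/V)$. Therefore
\begin{gather*}
	T(m,u,h)\ll\frac1V+\E_{n\leq N}\abs{A(n\bar u,a_1mu)},\\
	A(r,b)=\E_{v\leq V}\prod_{w\in\mathcal{W}}\Kl(b(r+v+w);q_1).
\end{gather*}
Put $\eta=V^{-\frac1{6\ell}}$. We call a pair $(r,b)$ modulo $q_1$, with $b$ a unit, \emph{large} if $\abs{A(r,b)}\geq\eta$. Since $A$ is bounded, it remains to show that the triples $(m,n,u)$ which lead to a large pair have density $O(q^{-c})$.

We write $b=\beta s^2$, where $\beta$ runs through at most four representatives of the square classes in $\Z_\rho^\times$. We treat each $\beta$ separately. Let $x$ be the lift of $r \bmod \rho$ used in Lemma~\ref{lm:large}. Since $q_1\mid\rho^4$, the formulas \eqref{eq:salie} and \eqref{eq:taylor} give
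\begin{equation}
	\abs{A(r,b)}=\abs{G_{x,\alpha}(\lambda)}\quad\text{ with }\quad\lambda=\Big(\frac{2s(r-x)^j/j!}{q_1}\Big)_{0\leq j\leq3}. \label{eq:lambda}
\end{equation}
Here $\alpha(v,y)$ is the product of the Jacobi symbols of the components of $y$. It does not depend on $r$ or $s$.

We first remove the set $\mathcal{E}$ of Lemma~\ref{lm:large}. By the divisor bound, two independent random pairs $(n,u)$ and $(n',u')$ satisfy $nu'\equiv n'u \bmod d$ with probability
\begin{equation}
	\ll q^{o(1)}\Big(\frac1{NU}+\frac1d\Big). \label{eq:collision}
\end{equation}
For $d=\rho\leq q_1^{1/2}$ this is $\ll q^{o(1)}V^3\rho^{-1}$ by \eqref{eq:NU}. The Cauchy--Schwarz inequality shows that the pairs with $n\bar u\in\mathcal{E}$ have density $\ll q^{o(1)}V^{-2}$. From now on we assume $x\notin\mathcal{E}$.

\textbf{Case III.1: $q_1=\rho^2$ or $q_1=p^3$.} For fixed $x$ the first two components of $\lambda$ determine $s$ and $r$ modulo $q_1$. If $q_1=\rho^2$, then $\lambda$ lies in $(\rho^{-2}\Z/\Z)^4$. If $q_1=p^3$, it lies in one of $p$ cosets of this group. In both situations Lemma~\ref{lm:large} shows that there are $O(q_1^{2/3}V^{161})$ large pairs altogether.

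A pair $(r,b)$ determines $mu$ and $mn$ modulo $q_1$. Both products are at most $MN$, and $q_1\geq q^{0.48}$. Hence each pair comes from at most $q^{o(1)}(1+MN/q_1)^2\ll q^{0.04}V^3$ triples. By \eqref{eq:NU} the density in question is
\[
	\ll V^{168}q_1^{\frac16}q^{-0.21}\ll q^{-0.04}.
\]

\textbf{Case III.2: $q_1=p^4$.} Now $\lambda$ lies in a group consisting of $p^3$ cosets of $(p^{-2}\Z/\Z)^4$. This is too many for the previous count, and we pass to differences of frequencies. Fix $x\notin\mathcal{E}$ and write $r=x+pz$. From each class $(s,z) \bmod p$ which contains a large pair we choose one such pair. Let $\mathcal{L}$ be the resulting set of frequencies \eqref{eq:lambda}.

We have $\eta\,\sharp\mathcal{L}\leq\sum_{\lambda\in\mathcal{L}}\varepsilon_\lambda G_{x,\alpha}(\lambda)$ for suitable $\varepsilon_\lambda$ of modulus one. The Cauchy--Schwarz inequality in $(v,y)$ gives
\[
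	\eta^2(\sharp\mathcal{L})^2\ll\sum_{\lambda,\lambda'\in\mathcal{L}}\abs{G_{x,1}(\lambda-\lambda')}.
\]
At most $p\,\sharp\mathcal{L}$ terms have $z\equiv z' \bmod p$. In the other terms $\lambda-\lambda'$ determines $sz^j-s'z'^j \bmod p$ for $0\leq j\leq3$. By the Vandermonde determinant this leaves at most two possibilities for $(s,z,s',z') \bmod p$, and thus for $(\lambda,\lambda')$. Lemma~\ref{lm:large} now yields
\[
	\eta^2(\sharp\mathcal{L})^2\ll V^{-\frac1{2\ell}}(\sharp\mathcal{L})^2+p\,\sharp\mathcal{L}+p^3V^{161}.
\]
We conclude that $\sharp\mathcal{L}\ll p^{\frac32}V^{81}$. Summing over $x$ we see that the large pairs have only $O(p^{\frac52}V^{81})$ different images $(r \bmod p^2,\ b \bmod p)$.

Since $Y<p\leq q^{\frac14}$, we have $N\leq q^{0.255}$, and therefore $M\geq q^{0.24}$ by \eqref{eq:sizes}. Two independent random triples have the same image only if $nu'\equiv n'u \bmod p^2$ and $mu\equiv m'u' \bmod p$. By \eqref{eq:NU} and \eqref{eq:collision} this happens with probability
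\[
	\ll q^{o(1)}\frac{V^3}{p^2}\Big(\frac1M+\frac1p\Big)\ll V^4p^{-2}q^{-0.24}.
\]
By the Cauchy--Schwarz inequality the density in question is
\[
	\ll\big(V^{85}p^{\frac12}q^{-0.24}\big)^{\frac12}\ll q^{-0.05}.
\]

All cases are now covered, and Theorem~\ref{th:kl} is proved. \qed

\end{document}
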